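\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title{On isospectral polyhedra of different genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the surface of the regular octahedron. We construct a polyhedral torus with five vertices whose Friedrichs Laplacian has the same eigenvalues as that of $X$, with the same multiplicities. Thus the spectrum of a connected polyhedral surface does not determine its genus, its number of vertices or its conical angles, and does not detect convexity. We also construct isospectral polyhedra of genera $g$ and $g+1$ for every $g\ge2$, and a polyhedral disk with the Neumann spectrum of a M\"obius band. None of these pairs can be obtained by Sunada's method. They come from a duality between flat line bundles that holds on every convex polyhedron.
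\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a closed connected surface glued from finitely many Euclidean triangles, and let $m$ be its flat conical metric. By the vertices of $X$ we mean the points where the total angle differs from $2\pi$. We write these angles as $\beta_k=2\pi(b_k+1)$. The Friedrichs Laplacian $\Delta^m$ has discrete spectrum, and
\begin{equation}\label{heat}
{\rm Tr}\,e^{-t\Delta^m}=\frac{{\rm Area}(X,m)}{4\pi t}+\frac1{12}\sum_k\Big(\frac{2\pi}{\beta_k}-\frac{\beta_k}{2\pi}\Big)+O(e^{-c/t}),\qquad t\to+0
\end{equation}
(see \cite{Cheeger}, \cite{Kok}). For a smooth metric the constant term of the heat trace is $\chi(X)/6$, so the spectrum determines the Euler characteristic \cite{Kac}, \cite{MS}. For a polyhedron, the Gauss--Bonnet theorem turns the constant term in (\ref{heat}) into
$$\frac{\chi(X)}6+\frac1{12}\sum_k\frac{b_k^2}{b_k+1}\,.$$
Here the topology is mixed with the angles, and (\ref{heat}) has no further terms that could separate them. Any other information has to come from non-local spectral invariants.

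The best understood of these is the determinant ${\rm det}\,\Delta^m$. In genus zero it was found, partly heuristically, by Aurell and Salomonson \cite{AS}. Their formula follows from the comparison formula of \cite{Kok} (see \cite{Kalvin}), and Kokotov and Korikov \cite{KK} recently derived it directly, by varying the vertices and the angles. The case of genus one is treated in \cite{KlK}. A second source of invariants is the wave trace. Its diffractive singularities were studied in \cite{Hil} and \cite{FHH}, in the latter paper with a view to the inverse spectral problem for polyhedra. Wave trace methods have solved that problem for non-obtuse plane trapezoids \cite{HLR}.

In the opposite direction, many isospectral surfaces have been constructed by Sunada's method \cite{Sunada} and its reformulation as transplantation \cite{Buser}, \cite{Berard}. Among them are the plane polygons of \cite{GWW}, their doubles, and the orientable and non-orientable Neumann isospectral surfaces of \cite{BW}. Two surfaces obtained in this way have the same Euler characteristic (see Remark \ref{notSunada}). For compact hyperbolic $2$-orbifolds, Doyle and Rossetti \cite{DR} proved that isospectrality always comes from an equivalence of representations. They also noted that this fails for \emph{disconnected} flat orbifolds. For instance, a square torus together with two copies of its quotient by $\mathbb Z/4$ is isospectral to three copies of its quotient by $\mathbb Z/2$.

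This leaves the first question of the inverse problem unanswered: does the spectrum of a connected polyhedron determine its genus and its number of vertices, the data that stay fixed in the variational formulas of \cite{KK}? We show that it does not, even for a Platonic solid. Throughout, isospectrality includes equality of multiplicities.

\begin{theorem}\label{main}
\begin{enumerate}
\item Let $X$ be a polyhedral sphere with six vertices of angle $4\pi/3$ and an isometry of order three, for example the surface of the regular octahedron. Then $X$ is isospectral to a polyhedral torus with five vertices, of angles
$$2\pi/3,\quad 2\pi/3,\quad 2\pi/3,\quad 4\pi,\quad 4\pi.$$
\item There are a polyhedral disk and a polyhedral M\"obius band with the same Neumann spectrum. The disk can be taken to be a half of the regular octahedron.
\item For every $g\ge2$ there are isospectral closed connected orientable polyhedral surfaces of genera $g$ and $g+1$.
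\end{enumerate}
\end{theorem}

To our knowledge, these are the first connected isospectral surfaces with different Euler characteristics. By the theorem of Burago and Zalgaller \cite{BZ}, every closed orientable polyhedral surface has a piecewise linear isometric embedding in $\mathbb R^3$. So the closed surfaces in Theorem \ref{main} can be realized as boundaries of solid polyhedra.

The eigenfunctions of one surface are obtained from those of the other by differentiation, rather than by cutting and pasting. The underlying device, that $D^*D$ and $DD^*$ have the same nonzero spectrum, is classical (see, e.g., \cite{Deift}). It is familiar from the Maass operators and from the two-dimensional Pauli operator. Two further observations are needed here. First, on a convex polyhedron there are pairs of flat line bundles for which a Cauchy--Riemann operator preserves the Friedrichs condition at every vertex. Second, one of the two bundles may define a covering of genus zero while the other defines a covering of genus one.

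The paper is organized in the following way.

In Section 2 we look at a tetrahedron, where all eigenfunctions are explicit and the duality can be seen directly.

In Section 3 we prove the duality for an arbitrary convex polyhedron.

In Section 4 we apply it to cyclic triple coverings and prove statements (1) and (2) of Theorem \ref{main}. We also describe the torus by a gluing rule and compare the result with the known formulas for the determinant.

Section 5 contains the proof of statement (3). A standard lemma on the behaviour of eigenfunctions near the vertices is proved in Appendix A.

\section{Toy model: two-valued eigenfunctions on a tetrahedron}

We start with the tetrahedron with four vertices $z_1,\dots,z_4$ of angle $\pi$, which is the reference surface in \cite{KK}. It is the quotient of the $\xi$-plane by the group generated by the half-turns $\xi\mapsto2\omega_k-\xi$. Here $\omega_1=0$, $\omega_4=\omega_2+\omega_3$, and $\omega_k$ lies over $z_k$.

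Consider two-valued functions on the tetrahedron that change sign around $z_1$ and $z_2$, but not around $z_3$ and $z_4$. Their lifts to the plane are the odd functions satisfying
\begin{equation}\label{quasi}
u(\xi+2\omega_2)=u(\xi),\qquad u(\xi+2\omega_3)=-u(\xi).
\end{equation}
If the two pairs of vertices are interchanged, one gets the even functions satisfying the same relations (\ref{quasi}).

Let $\Gamma$ be the set of $p\in\mathbb R^2$ for which $e^{i\langle p,\xi\rangle}$ satisfies (\ref{quasi}). Note that $0\notin\Gamma$. The two problems have the bases of eigenfunctions
$$\sin\langle p,\xi\rangle\qquad\text{and}\qquad\cos\langle p,\xi\rangle,\qquad p\in\Gamma/\pm1,$$
with the same eigenvalues $|p|^2$. The operator $\partial_\xi$ takes the elements of one basis to nonzero multiples of the elements of the other.

Hence the double coverings of the tetrahedron ramified over $\{z_1,z_2\}$ and over $\{z_3,z_4\}$ are isospectral. In this example they are also isometric, through the translation by $\omega_3$. However, the operator $\partial_\xi$ can be applied without knowing the eigenfunctions. What matters is that the curvature has been divided into two parts, each of total $2\pi$.

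\section{A duality for flat line bundles on convex polyhedra}

Let $Z$ be the Riemann sphere with the metric
\begin{equation}\label{metric}
m=C\prod_{k=1}^M|z-z_k|^{2b_k}|dz|^2,\qquad -1<b_k<0,\qquad\sum_{k=1}^Mb_k=-2,
\end{equation}
where $C>0$. Every polyhedral sphere whose conical angles are all less than $2\pi$ has this form \cite{Troyanov}. The point $z=\infty$ is not a vertex. Put $Z^\circ=Z\setminus\{z_1,\dots,z_M\}$.

Let $a=(a_1,\dots,a_M)$ be a real vector with $\sum_ka_k\in\mathbb Z$. A \emph{function of type $a$} is a function on the universal covering of $Z^\circ$ that is multiplied by $e^{2\pi ia_k}$ when its argument makes a positive turn around $z_k$. Equivalently, it is a section of the flat unitary line bundle with this monodromy. Its modulus is single-valued.

We denote by $\Delta^m_a$ the Friedrichs extension of the Laplacian defined on smooth functions of type $a$ that vanish near the vertices. By the Rellich theorem its spectrum is discrete. We write $E_\lambda(a)={\rm Ker}(\Delta^m_a-\lambda)$. For a closed polyhedral surface $X$, the eigenspaces of its Laplacian are denoted by $E_\lambda(X)$.

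\subsubsection*{\bf Eigenfunctions near the vertices.}
Let $(r,\varphi)$ be polar coordinates on a cone of angle $\beta$, and let $\lambda>0$, $c\in\mathbb R$. Suppose that $u$ is a smooth solution of $\Delta u=\lambda u$ for $0<r\le\epsilon$ with $u(r,\varphi+\beta)=e^{2\pi ic}u(r,\varphi)$. Its Fourier coefficients satisfy the Bessel equation, so
\begin{equation}\label{Fourier}
u=\sum_{\nu\in\frac{2\pi}{\beta}(c+\mathbb Z)}u_\nu(r)e^{i\nu\varphi},\qquad
u_\nu(r)=A_\nu J_{|\nu|}(r\sqrt\lambda)+B_\nu Y_{|\nu|}(r\sqrt\lambda).
\end{equation}

\begin{lemma}\label{local}
\begin{enumerate}
\item For $u$ as above, the following are equivalent: {\rm(i)} $u$ is bounded; {\rm(ii)} $u$ and $\nabla u$ are square integrable; {\rm(iii)} $B_\nu=0$ for all $\nu$.
\item For $\lambda>0$, the space $E_\lambda(a)$ consists exactly of the bounded smooth solutions of $\Delta u=\lambda u$ of type $a$. Likewise, let $\Sigma$ be any finite subset of a closed polyhedral surface $X$ containing its vertices. Then $E_\lambda(X)$ consists exactly of the bounded smooth solutions on $X\setminus\Sigma$.
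\end{enumerate}
\end{lemma}

The proof is given in Appendix A. Statement (2) has a consequence that we use several times. If a finite group $H$ acts on $X$ by orientation-preserving isometries, then
\begin{equation}\label{quotient}
E_\lambda(X/H)\cong E_\lambda(X)^H .
\end{equation}

\subsubsection*{\bf The intertwining operator.}
On the universal covering of $Z^\circ$ fix a branch of the function
$$\xi(z)=\sqrt C\int^z\prod_{k=1}^M(w-z_k)^{b_k}\,dw .$$
Since $\sum_kb_k=-2$, the form $d\xi$ is holomorphic and has no zeros, also at the points over $z=\infty$. Thus $\xi$ is a local coordinate everywhere on the covering, and
$$m=|d\xi|^2,\qquad\Delta=-4\partial_\xi\partial_{\bar\xi}.$$
A positive turn around $z_k$ multiplies $d\xi$ by $e^{2\pi ib_k}$. Therefore the antilinear operator
\begin{equation}\label{T}
Tu=\partial_\xi\bar u
\end{equation}
takes functions of type $a$ to functions of type $-a-b$, where $b=(b_1,\dots,b_M)$. It commutes with the differential expression $\Delta$, and
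\begin{equation}\label{TT}
T^2u=\partial_\xi\partial_{\bar\xi}u=-\tfrac14\Delta u .
\end{equation}
In general $T$ takes eigenfunctions to solutions that are unbounded at the vertices. The hypotheses of the next theorem exclude this.

\begin{theorem}\label{duality}
Let $m$ be the metric {\rm(\ref{metric})}, and suppose that
\begin{equation}\label{split}
a_k\ge0,\qquad a_k'\ge0,\qquad a_k+a_k'=-b_k,\qquad\sum_ka_k=\sum_ka_k'=1 .
\end{equation}
Then $\Delta^m_a$ and $\Delta^m_{a'}$ are isospectral. For every $\lambda>0$, the operator $T$ is an antilinear bijection of $E_\lambda(a)$ onto $E_\lambda(a')$.
\end{theorem}

\begin{proof}
Let $\lambda>0$ and $u\in E_\lambda(a)$. Then $Tu$ is a smooth solution of type $a'$ with the same $\lambda$. By Lemma \ref{local}(2), it belongs to $E_\lambda(a')$ provided that it is bounded near each vertex.

Near $z_k$ write $\xi={\rm const}+re^{i\varphi}$, where $r$ is the distance to $z_k$. A positive turn increases $\varphi$ by $\beta_k=2\pi(1+b_k)$. The function $\bar u$ is a bounded solution of type $-a$. By Lemma \ref{local}(1), its Fourier modes are multiples of
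$$J_{|\nu|}(r\sqrt\lambda)e^{i\nu\varphi},\qquad\nu=\frac{n-a_k}{1-a_k-a_k'},\qquad n\in\mathbb Z .$$
The denominator is positive. If $n\le0$, then $\nu\le0$, because $a_k\ge0$. If $n\ge1$, then $\nu\ge1$, because $a_k'\ge0$. So \emph{no exponent $\nu$ lies in the interval $(0,1)$}.

In polar coordinates,
$$\partial_\xi\big(f(r)e^{i\nu\varphi}\big)=\frac12\Big(f'(r)+\frac\nu rf(r)\Big)e^{i(\nu-1)\varphi}.$$
The recurrence relations $J_\mu'(x)\pm\mu x^{-1}J_\mu(x)=\pm J_{\mu\mp1}(x)$ now give
\begin{equation}\label{shift}
\partial_\xi\Big(J_{|\nu|}(r\sqrt\lambda)e^{i\nu\varphi}\Big)=\pm\frac{\sqrt\lambda}2\,J_{|\nu-1|}(r\sqrt\lambda)\,e^{i(\nu-1)\varphi},
\end{equation}
with the upper sign for $\nu\ge1$ and the lower sign for $\nu\le0$. Since $\bar u$ is smooth for $r>0$, the Fourier modes of $Tu$ are obtained by applying $\partial_\xi$ to those of $\bar u$. By (\ref{shift}), the expansion (\ref{Fourier}) of $Tu$ contains no Bessel functions of the second kind. Hence $Tu$ is bounded near $z_k$, by Lemma \ref{local}(1).

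We have shown that $TE_\lambda(a)\subset E_\lambda(a')$. Conditions (\ref{split}) are symmetric in $a$ and $a'$, so also $TE_\lambda(a')\subset E_\lambda(a)$. By (\ref{TT}), both compositions are equal to multiplication by $-\lambda/4\ne0$. Thus $T$ is a bijection.

It remains to consider $\lambda=0$. An element of $E_0(a)$ has zero gradient, so it is constant on the universal covering. Since $0\le a_k<1$ and $\sum_ka_k=1$, some $a_k$ is not an integer, and the constant must vanish. Hence $E_0(a)=0$, and in the same way $E_0(a')=0$.
\end{proof}

\section{A sphere and a torus with the same spectrum}

\subsection{Cyclic triple coverings}
Let $P$ and $Q$ be polynomials of degree three such that every root of $PQ$ has multiplicity one or two. Let $z_1,\dots,z_M$ be the distinct roots of $PQ$, and equip $Z$ with the metric
\begin{equation}\label{cubicmetric}
m=C\,|P(z)Q(z)|^{-2/3}|dz|^2 .
\end{equation}
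It has the form (\ref{metric}). The conical angle is $4\pi/3$ at a simple root of $PQ$ and $2\pi/3$ at a double root. The numbers
$$a_k=\tfrac13\,{\rm ord}_{z_k}P,\qquad a_k'=\tfrac13\,{\rm ord}_{z_k}Q$$
satisfy (\ref{split}).

Denote by $X_P$ and $X_Q$ the compact Riemann surfaces of the curves
$$y^3=P(z)\qquad\text{and}\qquad y^3=Q(z),$$
each with the lift of the metric (\ref{cubicmetric}). Neither polynomial is a cube, so both surfaces are connected.

The covering $X_P\to Z$ is totally ramified over each root of $P$. It is unramified elsewhere, including over $\infty$. By the Riemann--Hurwitz formula, $X_P$ has genus one if the roots of $P$ are distinct, and genus zero if $P$ has a double root. Over $z_k$ it has one point of angle $3\beta_k$ if $P(z_k)=0$, and three points of angle $\beta_k$ otherwise. The same applies to $X_Q$.

\begin{theorem}\label{cubic}
The polyhedral surfaces $X_P$ and $X_Q$ are isospectral.
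\end{theorem}

\begin{proof}
Zero is a simple eigenvalue of both surfaces, so let $\lambda>0$. The isometry $\varrho(z,y)=(z,e^{2\pi i/3}y)$ of $X_P$ gives a decomposition
\begin{equation}\label{decomp}
E_\lambda(X_P)=E^0\oplus E^1\oplus E^2,\qquad E^j=\{u:\ u\circ\varrho=e^{2\pi ij/3}u\}.
\end{equation}
By (\ref{quotient}), $E^0\cong E_\lambda(Z)$. Regarded as a multivalued function of $z$, an element of $E^1$ has the same monodromy as $y=P(z)^{1/3}$, that is, it has type $a$. Conversely, a function of type $a$ is single-valued on the part of $X_P$ over $Z^\circ$, and $\varrho$ multiplies it by $e^{2\pi i/3}$. So $E^1\cong E_\lambda(a)$ by Lemma \ref{local}(2). Finally, complex conjugation maps $E^1$ onto $E^2$.

This and the same argument for $X_Q$ give
\begin{align*}
\dim E_\lambda(X_P)&=\dim E_\lambda(Z)+2\dim E_\lambda(a),\\
\dim E_\lambda(X_Q)&=\dim E_\lambda(Z)+2\dim E_\lambda(a').
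\end{align*}
The right-hand sides are equal by Theorem \ref{duality}.
\end{proof}

Now take distinct points $z_1,\dots,z_5$, put
$$P=(z-z_1)(z-z_2)^2,$$
and choose $Q$ in one of two ways:
$$\text{(I)}\quad Q=(z-z_1)(z-z_3)(z-z_4),\qquad\text{(II)}\quad Q=(z-z_3)(z-z_4)(z-z_5).$$
In both cases $X_P$ is a sphere and $X_Q$ is a torus. The table lists the numbers of their vertices of each angle, and the constant term in (\ref{heat}).
$$
\begin{array}{cc|c|ccc|c}
&&\text{genus}&2\pi/3&4\pi/3&4\pi&\text{constant term}\\ \hline
\text{(I)}&X_P&0&0&6&0&5/12\\
&X_Q&1&3&0&2&5/12\\ \hline
\text{(II)}&X_P&0&0&9&1&1/2\\
&X_Q&1&3&3&3&1/2
\end{array}
$$

\subsection{Proof of Theorem \ref{main}(1)}
Let $X$ be as in the statement. An isometry of order three preserves orientation. It is therefore a conformal automorphism of the sphere, and has exactly two fixed points. The number of fixed vertices is congruent to $6$ modulo $3$, so it is zero.

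The quotient $Z=X/(\mathbb Z/3)$ is thus a polyhedral sphere with four vertices. Two of them, $z_1$ and $z_2$, come from the fixed points and have angle $2\pi/3$. The other two, $z_3$ and $z_4$, have angle $4\pi/3$. By (\ref{metric}), the metric of $Z$ is (\ref{cubicmetric}), with $P$ and $Q$ as in case (I).

A twice punctured sphere has only one connected triple covering. Hence $X$ is isometric to $X_P$, and by Theorem \ref{cubic} it is isospectral to the torus $X_Q$. \qed

\subsubsection*{\bf The gluing rule.}
Take the regular octahedron with unit edge, and let $A$, $B$ be the centres of two opposite faces. The three planes of symmetry through the line $AB$ cut the surface into six pieces. Each piece unfolds to a parallelogram $\Pi=AUBV$ with angle $\pi/3$ at $A$ and $B$, and with sides
$$|AU|=|BV|=1/\sqrt3,\qquad|UB|=|VA|=2/\sqrt3 .$$
The quotient $Z$ is the double of $\Pi$.

Take six copies $\Pi_j^\pm$, $j\in\mathbb Z/3$. Glue each side of $\Pi_j^+$ to the side with the same name of $\Pi_{j+s}^-$, matching equally named corners, where $s$ is given by the table
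$$
\begin{array}{l|cccc}
&AU&UB&BV&VA\\ \hline
\text{octahedron}&0&0&1&1\\
\text{torus}&0&2&2&1
\end{array}
$$
Each row defines a cyclic triple covering of $Z$, ramified at the corners where $s$ changes. The first is ramified at $A$ and $B$, so it is $X_P$. The second is ramified at $A$, $U$ and $V$, with the same monodromy at each, so it is $X_Q$. The two rules give an isospectral pair for any parallelogram with these angles.

\subsection{Proof of Theorem \ref{main}(2)}
Suppose that $P$ and $Q$ in case (I) have real coefficients. Then $\tau(z,y)=(\bar z,\bar y)$ is an orientation-reversing isometric involution of $X_P$ and of $X_Q$. It has exactly one fixed point over each point of $\mathbb R\cup\{\infty\}$, and no others. So its fixed set is one circle.

The quotients $\Omega_P=X_P/\tau$ and $\Omega_Q=X_Q/\tau$ are therefore connected polyhedral surfaces with one boundary component. Their Euler characteristics are $\chi(X_P)/2=1$ and $\chi(X_Q)/2=0$. Thus $\Omega_P$ is a disk and $\Omega_Q$ is a M\"obius band.

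Pulling back identifies $H^1(\Omega_P)$ with the $\tau$-even functions in $H^1(X_P)$. It doubles both the Dirichlet integral and the squared $L_2$-norm. Hence the Neumann eigenfunctions of $\Omega_P$ are the $\tau$-even eigenfunctions of $X_P$.

Since $\tau\varrho\tau=\varrho^{-1}$, the linear map $u\mapsto u\circ\tau$ preserves $E^0$ and interchanges $E^1$ and $E^2$ in (\ref{decomp}). So the multiplicity of $\lambda>0$ in the Neumann spectrum of $\Omega_P$ is
$$\dim\{u\in E_\lambda(Z):\ u(\bar z)=u(z)\}+\dim E_\lambda(a).$$
For $\Omega_Q$ one gets the same expression with $a'$ in place of $a$, and the two are equal by Theorem \ref{duality}. Zero is a simple eigenvalue in both cases.

For the regular octahedron, $Z$ is the double of $\Pi$ and has a reflection fixing its four vertices. These can therefore be placed on the real axis. Then $\Omega_P$ is the half of the octahedron cut off by a plane of symmetry through $AB$. \qed

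\begin{rem}\label{notSunada}
In Sunada's construction and in transplantation, two surfaces are glued from copies of one tile according to two permutation representations, which are equivalent as linear representations. Triangulate the tile. The number of cells of either surface lying over a given cell of the tile is the number of orbits of a certain subgroup, the same for both surfaces. This is the dimension of the space of vectors fixed by the subgroup, so the two numbers agree. Hence the Euler characteristics agree too, and no pair in Theorem \ref{main} arises in this way.
\end{rem}

The next two remarks check case (I) against known formulas. They are not used in the proofs.

\begin{rem}
Move $z_1,z_2,z_3,z_4$ to $0,\infty,p,q$, and scale the metric so that
$$m=|z|^{-4/3}|(z-p)(z-q)|^{-2/3}|dz|^2 .$$
For the regular octahedron, $p$ and $q$ are the roots of $z^2+5\sqrt2\,z-1$. In the coordinate $w=z^{1/3}$, the sphere $X_P$ has the metric $9|(w^3-p)(w^3-q)|^{-2/3}|dw|^2$. The Aurell--Salomonson formula \cite{KK} gives
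\begin{equation}\label{det}
\frac{{\rm det}\,\Delta}{\rm Area}={\rm const}\prod_{k<l}|w_k-w_l|^{1/18}={\rm const}'\,|pq|^{1/18}|p-q|^{1/6},
\end{equation}
where $w_1,\dots,w_6$ are the vertices.

The torus is the curve $y^3=z(z-p)(z-q)$, whose conformal type does not depend on $p$ and $q$. Its metric is $|(z-p)(z-q)|^{2/3}|dx|^2$, where $dx=dz/y^2$. Let $h_k^2|x-x_k|^{2b_k}|dx|^2$ be the leading term of this metric at a vertex $x_k$ of angle $2\pi(b_k+1)$. By the comparison formula of \cite{Kok}, the ratio ${\rm det}\,\Delta/{\rm Area}$ is a constant multiple of $\prod_kh_k^{b_k/(6(b_k+1))}$. At the three vertices over $\infty$ the factors are constant. At the other two, $b_k=1$, and $h_k$ is a constant multiple of $|p|^{2/3}|p-q|$ or of $|q|^{2/3}|p-q|$. This reproduces the dependence on $p$ and $q$ in (\ref{det}).
\end{rem}

\begin{rem}
The torus glued above has six geodesic loops of length $1$ based at its vertices of angle $4\pi$. The octahedron with unit edge has no loop of this length. The angle $\theta$ between the two ends is $\pi/3$ for three of the loops and $5\pi/3$ for the other three. The diffraction coefficient of the cone of angle $4\pi$ is proportional to $1/\cos(\theta/2)$, so the leading contributions of these loops to the wave trace (see \cite{Hil}) cancel.
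\end{rem}

\section{Polyhedra of higher genus}

To raise the genus we cover $X_P$ and $X_Q$ in such a way that both acquire the same new eigenvalues. This step is a variant of Sunada's argument \cite{Sunada}.

\subsubsection*{\bf Two finite groups.}
We need a finite group $G$ and an epimorphism $\pi:G\to(\mathbb Z/3)^2$, with kernel $N$, such that:
\begin{itemize}
\item[($*$)] there are elements $\sigma_1,\sigma_2\in G$ of order three with $\pi(\sigma_1)=(1,0)$, $\pi(\sigma_2)=(0,1)$, and each coset $N\sigma_j$ is a single conjugacy class.
\end{itemize}
We use two such groups.

The group $G_{27}$ consists of the upper unitriangular $3\times3$ matrices over $\mathbb F_3$, and $N\cong\mathbb Z/3$ is its centre. Every nontrivial element has order three. The conjugacy class of a non-central element $\sigma$ is $N\sigma$.

The group $G_{36}$ is the semidirect product $\mathbb F_4\rtimes(\mathbb Z/3)^2$, with $N=\mathbb F_4$. Here $(i,j)$ acts as multiplication by $\zeta^{i+j}$, where $\zeta$ generates $\mathbb F_4^*$. If $i+j\ne0$ in $\mathbb Z/3$, then $1-\zeta^{i+j}$ is invertible. In that case all elements of $\pi^{-1}(i,j)$ are conjugate under $N$, and they all have order three.

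\subsubsection*{\bf The coverings.}
Take $G=G_{27}$ with $P,Q$ as in case (I) or (II), or take $G=G_{36}$ with $P,Q$ as in case (I). Remove from $Z^\circ$ any $s\ge0$ further points. The fundamental group of the remaining surface is generated by loops $\gamma_1,\dots,\gamma_M$ around the $z_k$ and loops $\delta_1,\dots,\delta_s$ around the new points. The only relation is
$$\gamma_1\cdots\gamma_M\delta_1\cdots\delta_s=1 .$$

We define a homomorphism $\phi$ from this group to $G$. Let each $\phi(\delta_l)$ be a nontrivial element of $N$. For $k\ge2$ choose $\phi(\gamma_k)$ so that
\begin{equation}\label{lift}
\pi(\phi(\gamma_k))=({\rm ord}_{z_k}P,\ {\rm ord}_{z_k}Q)\bmod3,
\end{equation}
and so that $\phi(\gamma_3)\ne\phi(\gamma_4)$. The relation determines $\phi(\gamma_1)$. Since $\deg P=\deg Q=3$, formula (\ref{lift}) holds for $k=1$ as well.

All the elements $\phi(\gamma_k)$ have order three. For $G_{36}$ this is because the right-hand sides of (\ref{lift}) are $(1,1)$, $(2,0)$, $(0,1)$, $(0,1)$.

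The homomorphism $\phi$ is onto. Indeed, its image projects onto $(\mathbb Z/3)^2$ and contains the nontrivial element $\phi(\gamma_3)\phi(\gamma_4)^{-1}$ of $N$. The conjugates of this element under the image generate $N$.

Let $W\to Z$ be the connected ramified Galois covering with group $G$ defined by $\phi$, equipped with the lifted metric. By (\ref{lift}),
$$X_P=W/N\langle\sigma_2\rangle,\qquad X_Q=W/N\langle\sigma_1\rangle .$$
Put
$$Y_P=W/\langle\sigma_2\rangle,\qquad Y_Q=W/\langle\sigma_1\rangle .$$
These are closed connected orientable polyhedral surfaces.

\begin{prop}\label{higher}
The surfaces $Y_P$ and $Y_Q$ are isospectral.
\end{prop}

\begin{proof}
Let $E=E_\lambda(W)$, and let $\psi$ be the character of $G$ on $E$. For $\sigma=\sigma_1$ or $\sigma_2$ we have
$$\dim E^{\langle\sigma\rangle}=\tfrac13\big(\dim E+\psi(\sigma)+\psi(\sigma^{-1})\big).$$
By ($*$), the character $\psi$ is constant on $N\sigma$ and on $N\sigma^{-1}$. Hence
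$$\dim E^{N\langle\sigma\rangle}=\tfrac13\big(\dim E^N+\psi(\sigma)+\psi(\sigma^{-1})\big).$$
The difference of these dimensions is $\frac13(\dim E-\dim E^N)$ for both choices of $\sigma$. In view of (\ref{quotient}),
$$\dim E_\lambda(Y_P)-\dim E_\lambda(X_P)=\dim E_\lambda(Y_Q)-\dim E_\lambda(X_Q).$$
It remains to apply Theorem \ref{cubic}.
\end{proof}

\subsubsection*{\bf Proof of Theorem \ref{main}(3).}
We compute the two genera by the Riemann--Hurwitz formula. Both surfaces cover $Z$ with degree $d=|G|/3$. The monodromy of $W/\langle\sigma\rangle$ is the action of $G$ on the cosets of $\langle\sigma\rangle$.

A nontrivial element of $G$ fixes a coset only if it is conjugate to $\sigma$ or to $\sigma^{-1}$. These two elements are not conjugate to each other, since their images under $\pi$ differ. By ($*$), their centralizers have order $|G|/|N|=9$. So an element of $N\sigma^{\pm1}$ fixes exactly three cosets, and every other nontrivial element fixes none.

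It follows from (\ref{lift}) that $z_k$ contributes $2d/3$ to the total ramification of $Y_P$ if $P(z_k)=0$, and $2d/3-2$ otherwise. A nontrivial element of $N$ acts as three $3$-cycles if $d=9$, and as six transpositions if $d=12$. So each of the $s$ new points contributes $6$.

Let $n_P$ be the number of $k$ with $P(z_k)\ne0$, and define $n_Q$ in the same way. Then
$$g(Y_P)=1+\frac{d(M-3)}3-n_P+3s,\qquad g(Y_Q)=1+\frac{d(M-3)}3-n_Q+3s .$$
The three choices give
$$
\begin{array}{cc|cccc|cc}
G&\text{case}&d&M&n_P&n_Q&g(Y_P)&g(Y_Q)\\ \hline
G_{27}&\text{(I)}&9&4&2&1&2+3s&3+3s\\
G_{36}&\text{(I)}&12&4&2&1&3+3s&4+3s\\
G_{27}&\text{(II)}&9&5&3&2&4+3s&5+3s
\end{array}
$$
Every pair $(g,g+1)$ with $g\ge2$ occurs in this table. Together with Proposition \ref{higher}, this completes the proof of Theorem \ref{main}. \qed

\begin{rem}
The construction does not give the pair of genera $(1,2)$, or a difference of genera larger than one. Statement (2) concerns the Neumann condition only: the $\tau$-odd functions on $X_Q$ are sections of the orientation bundle of the M\"obius band, rather than functions on it. Both surfaces in that statement have interior conical points, so nothing is asserted about plane domains.
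\end{rem}

\appendix

\section{Proof of Lemma \ref{local}}

\subsubsection*{\bf Statement (1).}
If $u$ is bounded, then so is each $u_\nu$. The function $Y_{|\nu|}$ is unbounded at zero and $J_{|\nu|}$ is bounded, so (i) implies (iii).

If $\nabla u$ is square integrable, then $\int_0^\epsilon|u_\nu'|^2r\,dr<\infty$. If $B_\nu\ne0$, then $|u_\nu'(r)|$ is at least a positive multiple of $1/r$ for small $r$, and this integral diverges. So (ii) implies (iii).

Now assume (iii), and decrease $\epsilon$ so that $\epsilon\sqrt\lambda\le1$. Write
$$J_\mu(x)=\frac{(x/2)^\mu}{\Gamma(\mu+1)}\,j_\mu(x).$$
For $\mu\ge0$ and $0\le x\le1$, the power series of $j_\mu$ is alternating with decreasing terms. Also $j_\mu'(x)=-xj_{\mu+1}(x)/(2\mu+2)$. Hence $3/4\le j_\mu\le1$ and $|j_\mu'|\le1/2$ on $[0,1]$, uniformly in $\mu$.

We have
$$u_\nu(r)=u_\nu(\epsilon)\Big(\frac r\epsilon\Big)^{|\nu|}\frac{j_{|\nu|}(r\sqrt\lambda)}{j_{|\nu|}(\epsilon\sqrt\lambda)}\,.$$
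Therefore $|u_\nu(r)|\le\frac43|u_\nu(\epsilon)|$. Since $\int_0^\epsilon\nu^2(r/\epsilon)^{2|\nu|}r^{-1}dr=|\nu|/2$, we also get
$$\int_0^\epsilon\Big(|u_\nu'|^2+\frac{\nu^2}{r^2}|u_\nu|^2\Big)r\,dr\le{\rm const}\,(1+|\nu|)\,|u_\nu(\epsilon)|^2,$$
with a constant independent of $\nu$. The function $u(\epsilon,\cdot)$ is smooth, so $u_\nu(\epsilon)$ decays faster than any power of $|\nu|$. Summing over $\nu$ gives (i) and (ii).

\subsubsection*{\bf Statement (2).}
The argument is the same in both cases. In the first case put $\Sigma=\{z_1,\dots,z_M\}$. Let $r$ be the distance to $\Sigma$. For small $\delta>0$, let $\chi_\delta$ be equal to $0$ for $r\le\delta^2$, equal to $1$ for $r\ge\delta$, and linear in $\log r$ in between. Then $\|\nabla\chi_\delta\|^2_{L_2}=O(1/|\log\delta|)$.

If $u$ is bounded, smooth outside $\Sigma$, and has finite Dirichlet integral, then
$$\|\nabla((1-\chi_\delta)u)\|_{L_2}\le\|\nabla u\|_{L_2(r<\delta)}+\sup|u|\,\|\nabla\chi_\delta\|_{L_2}\to0\qquad(\delta\to0).$$
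Thus $u$ belongs to the $H^1$-closure $\mathcal D$ of the smooth functions vanishing near $\Sigma$. In particular, adding regular points to $\Sigma$ does not change $\mathcal D$. So $\mathcal D$ is the form domain of the Friedrichs Laplacian.

An eigenfunction belongs to $\mathcal D$, and it is smooth outside $\Sigma$ by elliptic regularity. By statement (1) it is bounded.

Conversely, let $u$ be a bounded smooth solution outside $\Sigma$. By statement (1) it has finite Dirichlet integral, so $u\in\mathcal D$. The identity $(\nabla u,\nabla v)=\lambda(u,v)$ holds for smooth $v$ vanishing near $\Sigma$, and by continuity for all $v\in\mathcal D$. Hence $u$ is an eigenfunction of the Friedrichs Laplacian. \qed

\begin{thebibliography}{99}

\bibitem{AS} E. Aurell, P. Salomonson. \emph{Further results on functional determinants of Laplacians in simplicial complexes.} arXiv:hep-th/9405140.

\bibitem{Berard} P. B\'erard. \emph{Transplantation et isospectralit\'e I.} Math. Ann. 292 (1992), 547--559.

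\bibitem{BW} P. B\'erard, D. Webb. \emph{One can't hear orientability of surfaces.} Math. Z. 300 (2022), 139--160.

\bibitem{BZ} Yu. Burago, V. Zalgaller. \emph{Isometric piecewise linear immersions of two-dimensional manifolds with polyhedral metrics into $\mathbb R^3$.} St. Petersburg Math. J. 7 (1996), 369--385.

\bibitem{Buser} P. Buser. \emph{Isospectral Riemann surfaces.} Ann. Inst. Fourier 36 (1986), 167--192.

\bibitem{Cheeger} J. Cheeger. \emph{Spectral geometry of singular Riemannian spaces.} J. Differential Geom. 18 (1983), 575--657.

\bibitem{Deift} P. Deift. \emph{Applications of a commutation formula.} Duke Math. J. 45 (1978), 267--310.

\bibitem{DR} P. Doyle, J. P. Rossetti. \emph{Laplace-isospectral hyperbolic 2-orbifolds are representation-equivalent.} arXiv:1103.4372.

\bibitem{FHH} G. A. Ford, A. Hassell, L. Hillairet. \emph{Wave propagation on Euclidean surfaces with conical singularities. I: Geometric diffraction.} arXiv:1505.01043.

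\bibitem{GWW} C. Gordon, D. Webb, S. Wolpert. \emph{Isospectral plane domains and surfaces via Riemannian orbifolds.} Invent. Math. 110 (1992), 1--22.

\bibitem{HLR} H. Hezari, Z. Lu, J. Rowlett. \emph{The Dirichlet isospectral problem for trapezoids.} arXiv:2009.00714.

\bibitem{Hil} L. Hillairet. \emph{Contribution of periodic diffractive geodesics.} J. Funct. Anal. 226 (2005), 48--89.

\bibitem{Kac} M. Kac. \emph{Can one hear the shape of a drum?} Amer. Math. Monthly 73 (1966), no. 4, part II, 1--23.

\bibitem{Kalvin} V. Kalvin. \emph{Polyakov--Alvarez type comparison formulas for determinants of Laplacians on Riemann surfaces with conical singularities.} J. Funct. Anal. 280 (2021), 108866.

\bibitem{KlK} Yu. Klochko, A. Kokotov. \emph{Genus one polyhedral surfaces, spaces of quadratic differentials on tori and determinants of Laplacians.} arXiv:math/0605614.

\bibitem{Kok} A. Kokotov. \emph{Polyhedral surfaces and determinant of Laplacian.} Proc. Amer. Math. Soc. 141 (2013), 725--735.

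\bibitem{KK} A. Kokotov, D. Korikov. \emph{On an infinitesimal Polyakov formula for genus zero polyhedra.} arXiv preprint, April 2025.

\bibitem{MS} H. P. McKean, I. M. Singer. \emph{Curvature and the eigenvalues of the Laplacian.} J. Differential Geom. 1 (1967), 43--69.

\bibitem{Sunada} T. Sunada. \emph{Riemannian coverings and isospectral manifolds.} Ann. of Math. 121 (1985), 169--186.

\bibitem{Troyanov} M. Troyanov. \emph{Les surfaces euclidiennes \`a singularit\'es coniques.} Enseign. Math. 32 (1986), 79--94.

\end{thebibliography}
\end{document}
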